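\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\textnormal{D}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\T}{\vartheta}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[Supercritical Euler-Boussinesq system]{Global well-posedness and blow-up for the Euler-Boussinesq system with supercritical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
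We study the two-dimensional Euler-Boussinesq system when the thermal diffusion is weaker than $|\DD|$. We prove global well-posedness for the diffusion $|\DD|/\MM(|\DD|)$ under the Osgood condition $\int^\infty dr/(r\MM(r))=\infty$. For the diffusion $|\DD|^\beta$ and every $\beta<\frac12$, we construct a solution which starts from rest, is driven by forces that are smooth in space and time, and blows up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

The Euler-Boussinesq system
\begin{equation}\label{B}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\nabla p=\theta e_2+f_v\\
\partial_t\theta+v\cdot\nabla\theta+\mathcal L\theta=f_\theta\\
\dv v=0\\
v_{|t=0}=v^0,\quad\theta_{|t=0}=\theta^0
\end{array}\right.
\end{equation}
describes an inviscid fluid in $\RR^2$ which is moved by buoyancy. The unknowns are the velocity $v$, the temperature $\theta$ and the pressure $p$. The forces $f_v,f_\theta$ are given, and $e_2=(0,1)$. The operator $\mathcal L$ accounts for heat diffusion, the basic example being $\mathcal L=|\DD|^\beta$. The vorticity $\omega=\partial_1v_2-\partial_2v_1$ is transported with the source $\partial_1\theta$, and one would like to know how much diffusion is needed to keep this source under control.

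Global well-posedness was obtained by Chae \cite{Chae} for $\beta=2$ and by Hmidi and Zerguine \cite{HZ} for $1<\beta<2$. The critical case $\beta=1$ is due to Hmidi, Keraani and Rousset \cite{HKR}, who discovered that $\omega+\partial_1|\DD|^{-1}\theta$ obeys a better equation than $\omega$. Hmidi \cite{H} then reached $\mathcal L=|\DD|/\log^\alpha(\lambda+|\DD|)$ for $0\le\alpha\le\frac12$ and $\lambda\ge e^4$. To our knowledge this is the weakest diffusion for which global regularity has been proved. For logarithmic modifications of the velocity see \cite{CW}, and for the system with fractional viscosity see \cite{LWXY} and its references.

Singularities are known when $\mathcal L=0$. Chen and Hou \cite{CH} obtained them in the presence of a boundary. In the plane, C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} constructed a blow-up with $C^{1,\alpha}$ forces, and Alp\"oge and Buckmaster \cite{AB} one with $C^\infty$ forces. We know of no singularity for \eqref{B} with a diffusion of positive order.

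In this paper we make progress from both ends. Let first $\mathcal L=|\DD|/\MM(|\DD|)$, where $\MM:[0,\infty[\to[1,\infty[$ is smooth and nondecreasing, and
\begin{equation}\label{Hm}
\begin{gathered}
r^j|\MM^{(j)}(r)|\le C_j\MM(r)\quad(j\in\NN),\qquad \MM(r)\le C_\e(1+r)^\e\quad(\e>0),\\
e^{-t\mathcal L}\ \text{is the convolution with a probability measure for each }t>0.
\end{gathered}
\end{equation}

\begin{theo}\label{th1}
Assume \eqref{Hm} and
$$\int_1^\infty\frac{dr}{r\,\MM(r)}=\infty.$$
Let $s>2$, $v^0,\theta^0\in H^s$ with $\dv v^0=0$, and $f_v,f_\theta\in L^\infty_{\rm loc}(\RR_+;H^s)$. Then \eqref{B} has a unique global solution $(v,\theta)\in C(\RR_+;H^s)$.
\end{theo}

Our main result shows that no such theorem can hold for diffusions of order less than $\frac12$.

\begin{theo}\label{th2}
Let $0<\beta<\frac12$ and $\mathcal L=|\DD|^\beta$. There exist forces $f_v,f_\theta\in C_c^\infty(]0,\infty[;H^\infty)$ and a time $T<\infty$ such that the solution of \eqref{B} with $v^0=0$, $\theta^0=0$ belongs to $C^\infty([0,T[;H^\infty)$ and satisfies
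$$\limsup_{t\to T}\|\nabla\theta(t)\|_{L^\infty}=\infty,\qquad\int_0^T\|\omega(t)\|_{L^\infty}dt=\infty.$$
\end{theo}

\begin{rema}
Theorem \ref{th1} applies to $\MM(r)=\log^\alpha(\lambda+r)$ for all $\alpha\in[0,1]$ and $\lambda\ge e$. Indeed $\MM$, and therefore $r/\MM(r)$, is a complete Bernstein function \cite[Chapter 7]{SSV}, so that $e^{-t\mathcal L}$ is subordinate to the Poisson semigroup. This doubles the range of \cite{H}. We work with Sobolev data, and do not treat the critical Besov data of \cite{HKR,H}.
\end{rema}

\begin{rema}
For $\mathcal L=|\DD|^\beta$ the system is invariant under
$$(v,\theta)\mapsto(\lambda^{\beta-1}v,\lambda^{2\beta-1}\theta)(\lambda^\beta t,\lambda x).$$
Thus Theorem \ref{th2} covers the whole range in which the maximum principle for $\theta$ is supercritical for the scaling. We do not settle the case $\frac12\le\beta<1$, nor the question of blow-up without forces.
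\end{rema}

The proof of Theorem \ref{th1} uses the unknown of \cite{HKR,H}. The gain comes from a commutator estimate of Calder\'on type, in which all the low frequencies of $\theta$ are paid for at once by $\|\theta\|_{L^\infty}$.

The proof of Theorem \ref{th2} is a cascade of layers, a method introduced by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and applied with a weak viscosity in \cite{CMZZ}. From \cite{AB} we take the following scheme. A tiny wave is amplified by an unstable temperature gradient, its vorticity is brought back to zero, and the larger gradient that it leaves behind amplifies the next wave. The order of the approximation tends to infinity along the cascade. Plane waves on affine flows are classical \cite{CC}, and the use of the Lagrangian coordinates of the previous stage is also found in \cite{OAI}.

Diffusion imposes a new constraint. A wave of frequency $\lambda$ in a gradient $G$ grows at a rate at most $\sqrt G$ and is damped at the rate $\lambda^\beta$, while $G\lesssim\lambda$ because $\theta$ is bounded. To reach every $\beta<\frac12$, consecutive frequencies must therefore be close on a logarithmic scale, and almost none of the temperature contrast may be lost from one stage to the next. Two devices make this possible. First, we use thin layers, which we construct to any order, together with the mean flow that they induce, by an iteration in an anisotropic $H^{-1/2}$ norm. Second, we stop the \emph{whole} layer at one instant. This is done by four auxiliary waves, themselves amplified by the instability, and rests on a controllability property of a Burgers equation.

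Section \ref{s2} fixes the notations. Section \ref{s3} contains the commutator estimates and Section \ref{s4} the proof of Theorem \ref{th1}. Thin layers are constructed in Section \ref{s5} and are stopped in Section \ref{s6}. Theorem \ref{th2} is proved in Section \ref{s7}. Two lemmas on ordinary differential equations are left to the appendix.

\section{Notations and preliminaries}\label{s2}

\subsection{Notations}
$A\lesssim B$ stands for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. We write $\xi^\perp=(-\xi_2,\xi_1)$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $H^\infty=\bigcap_sH^s(\RR^2)$. The Leray projector is denoted by $\PP$, and a dot is a time derivative. The spectrum of a function is the support of its Fourier transform in $x$. A scalar or vector function is odd if $f(-x)=-f(x)$.

\subsection{Classical tools}
We use the Littlewood-Paley operators $\Delta_q,S_q$, their homogeneous versions $\dot\Delta_q,\dot S_q$, and Bernstein's inequalities, as in \cite{BCD}. We also need two classical theorems.

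$\bullet$ (Coifman-Meyer \cite{CM}.) A bilinear multiplier whose symbol satisfies $|\partial^\alpha\sigma(\xi,\xi')|\le C_\alpha(|\xi|+|\xi'|)^{-|\alpha|}$ for all $\alpha$ maps $L^p\times L^\infty$ to $L^p$ for $1<p<\infty$. Its norm is controlled by finitely many $C_\alpha$.

$\bullet$ (Poincar\'e-Miranda.) A continuous map from a box of $\RR^n$ to $\RR^n$ has a zero if, for each $i$, its $i$-th component has opposite signs on the two faces orthogonal to the $i$-th axis.

\section{Commutators and smoothing effect}\label{s3}

In this section and the next we assume \eqref{Hm}, and we set $\mathcal R=\partial_1\mathcal L^{-1}=\MM(|\DD|)\partial_1/|\DD|$.

\begin{prop}\label{comm}
If $\dv v=0$, then for all $q,N\in\NN$,
\begin{align}
\|[\Delta_q,v\cdot\nabla]\theta\|_{L^8}&\lesssim\|\nabla v\|_{L^8}\|\theta\|_{L^\infty},\label{c1}\\
\|[\mathcal R,v\cdot\nabla]\theta\|_{L^8}&\lesssim\|\nabla v\|_{L^8}\big(\MM(2^N)\|\theta\|_{L^\infty}+2^{-N/4}\|\theta\|_{C^{1/2}}\big),\label{c2}\\
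\|[\mathcal R,v\cdot\nabla]\theta\|_{C^{1/8}}&\lesssim\|v\|_{C^{3/4}}\big(\|\theta\|_{C^{1/2}}+\|\theta\|_{L^2}\big).\label{c3}
\end{align}
\end{prop}

\begin{proof}
For $\phi\in\mathcal S$, the condition $\dv v=0$ gives
$$[\phi\,\star,v\cdot\nabla]\theta(x)=\int\nabla\phi(z)\cdot\big(v(x-z)-v(x)\big)\big(\theta(x-z)-\theta(x)\big)dz.$$
This yields \eqref{c1}. For $c_q=[\mathcal R\Delta_q,v\cdot\nabla]\theta$, $q\ge0$, it also yields
\begin{gather*}
\|c_q\|_{L^8}\lesssim\MM(2^q)2^{-q/2}\|\nabla v\|_{L^8}\|\theta\|_{C^{1/2}},\\
2^{q/4}\|c_q\|_{L^\infty}+2^{-q/2}\|c_q\|_{C^{1/2}}\lesssim\MM(2^q)\|v\|_{C^{3/4}}\|\theta\|_{C^{1/2}}.
\end{gather*}
By interpolation the $c_q$ are summable in $C^{1/8}$. Each of the two terms of $c_{-1}$ is bounded in $C^{1/2}$ by $C\|v\|_{C^{1/2}}\|\theta\|_{L^2}$, by Bernstein's inequality. This proves \eqref{c3}.

To get \eqref{c2} it remains to show that $\|[T,v\cdot\nabla]\theta\|_{L^8}\lesssim\|\nabla v\|_{L^8}\|\theta\|_{L^\infty}$ for $T=\mathcal RS_N/\MM(2^N)$. The symbol of $T$ satisfies $|\partial^\alpha T(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ uniformly in $N$. We split the commutator into
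\begin{multline*}
\sum_q[T,\dot S_{q-4}v\cdot\nabla]\dot\Delta_q\theta+T\sum_q\dot\Delta_qv\cdot\nabla\dot S_{q+5}\theta\\
-\sum_{|q-q'|\le4}\dot\Delta_qv\cdot\nabla T\dot\Delta_{q'}\theta-\sum_q\dot\Delta_qv\cdot\nabla T\dot S_{q-4}\theta.
\end{multline*}
The first three sums are Coifman-Meyer multipliers acting on $(\nabla v,\theta)$. For the first one, write $T(\xi+\xi')-T(\xi')=\int_0^1\xi\cdot\nabla T(\xi'+\tau\xi)d\tau$. Moreover $T$ is bounded on $L^8$. The terms of the last sum have spectrum in dyadic rings and are pointwise bounded by $C2^q|\dot\Delta_qv|\,\|\theta\|_{L^\infty}$, so the Littlewood-Paley theorem applies.
\end{proof}

The next inequality is proved in \cite{H} for logarithmic $\MM$.

\begin{prop}\label{bern}
For $q\in\NN$ and $f=\Delta_q\theta$ we have
$$\int(\mathcal Lf)f^7dx\gtrsim\frac{2^q}{\MM(2^q)}\|f\|_{L^8}^8.$$
\end{prop}

\begin{proof}
Let $\mu_t$ be the symmetric probability measure defining $e^{-t\mathcal L}$. Then
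$$2\langle(1-e^{-t\mathcal L})f_1,f_2\rangle=\iint\big(f_1(x)-f_1(x-z)\big)\big(f_2(x)-f_2(x-z)\big)d\mu_t(z)dx.$$
We have $(a-b)(a^7-b^7)\gtrsim(|a|^3a-|b|^3b)^2\gtrsim|a-b|^8$. Put $F=|f|^3f$. For any $\tau>0$ we obtain, using Jensen's inequality in the last step,
$$\langle\mathcal Lf,f^7\rangle\gtrsim\langle\mathcal LF,F\rangle\ge\tau^{-1}\langle(1-e^{-\tau\mathcal L})F,F\rangle\gtrsim\tau^{-1}\|(1-e^{-\tau\mathcal L})f\|_{L^8}^8.$$
Take $\tau=2^{-q}\MM(2^q)$. On the ring $|\xi|\asymp2^q$ the symbol of $\tau\mathcal L$ is comparable to $1$, with bounded rescaled derivatives. Hence $\|f\|_{L^8}\lesssim\|(1-e^{-\tau\mathcal L})f\|_{L^8}$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s4}

Since $\mathcal L$ is a nonnegative multiplier, the usual energy method gives a unique local $H^s$ solution. It continues as long as $\nabla v$ and $\nabla\theta$ stay bounded. We prove these bounds on a finite time interval, with constants depending on the interval and on the data.

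The positivity of $e^{-t\mathcal L}$ gives the $L^p$ maximum principle for $\partial_t+v\cdot\nabla+\mathcal L$. So $\theta$ is bounded in $L^2\cap L^\infty$, and $v$ is bounded in $L^2$. Let $\Omega(t)=2+\sup_{\tau\le t}\|\omega(\tau)\|_{L^8}$. Proposition \ref{bern} and \eqref{c1} give, for $q\in\NN$,
$$\frac d{dt}\|\Delta_q\theta\|_{L^8}+\frac{c2^q}{\MM(2^q)}\|\Delta_q\theta\|_{L^8}\lesssim\Omega.$$
As $\theta^0\in W^{1,8}$, we deduce
\begin{equation}\label{smooth}
\|\Delta_q\theta\|_{L^8}\lesssim2^{-q}\MM(2^q)\Omega,\qquad\|\theta\|_{C^{1/2}}\lesssim\Omega.
\end{equation}
The function $\Gamma=\omega+\mathcal R\theta$ solves
\begin{equation}\label{Gam}
\partial_t\Gamma+v\cdot\nabla\Gamma=-[\mathcal R,v\cdot\nabla]\theta+\operatorname{curl}f_v+\mathcal Rf_\theta.
\end{equation}
Choose $2^N\asymp\Omega^4$. By \eqref{c2} and \eqref{smooth}, the right-hand side is $O(\Omega\,\MM(\Omega^4))$ in $L^8$. Splitting at the same frequency, we get $\|\mathcal R\theta\|_{L^8}\lesssim\MM(\Omega^4)$, so that $\|\mathcal R\theta\|_{L^8}\le\Omega/2+C$. Therefore
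$$\Omega(t)\le C+C\int_0^t\Omega\,\MM(\Omega^4)d\tau.$$
Since $\int^\infty dr/(r\MM(r^4))=\infty$, Osgood's lemma shows that $\Omega$ is bounded.

It follows that $v$ is bounded in $C^{3/4}$ and $\theta$ in $C^{1/2}$. By \eqref{c3}, $\mathcal R\theta$ and the right-hand side of \eqref{Gam} are bounded in $C^\e$, where $\e=\min(\frac18,s-2)$. Thus $\|\omega\|_{L^\infty}\le C$ and $\|\omega\|_{C^\e}\le Ce^{V}$, with $V(t)=\int_0^t\|\nabla v\|_{L^\infty}$. Now
$$\dot V\lesssim\|\omega\|_{L^8}+(1+\|\omega\|_{L^\infty})\log(e+\|\omega\|_{C^\e})\lesssim1+V,$$
so $\nabla v$ is bounded. The maximum principle applied to $\nabla\theta$ concludes the proof.\qed

\section{Thin layers}\label{s5}

\subsection{One step of the cascade}
From now on $0<\beta<\frac12$. For $U=(v,\theta)$ with $\dv v=0$ we set
$$\EE_\kappa(U)=\big(\partial_tv+\PP(v\cdot\nabla v-\theta e_2),\ \partial_t\theta+v\cdot\nabla\theta+\kappa|\DD|^\beta\theta\big).$$
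The \emph{rescaling} of $U$ by $(t_0,\sigma,\ell)$ is
$$\Big(\frac v{\sigma\ell},\frac\theta{\sigma^2\ell}\Big)\Big(t_0+\frac t\sigma,\ell x\Big).$$
It changes $\kappa$ into $\kappa/(\sigma\ell^\beta)$. The rescaling by $(0,1,\ell)$ is called the \emph{zoom} by $\ell$. We fix $0<\eta\le\frac1{100}$ such that
$$c_0:=\frac{1-\eta}2-\beta(1+12\eta)>0,$$
and we put $b=1+c_0/4$ and $\iota=\eta/100$. For small $h>0$ we write $\LL=\log(1/h)$.

\begin{defi}
An odd pair $U\in C^1([-\LL^2,0];H^\infty)$ is \emph{$h$-stratified} if its spectrum lies in $\{|\xi|\le h^\eta\}$ and, for all $t\in[-\LL^2,0]$,
$$\|\nabla v(t)\|_{L^\infty}\le h^\eta,\qquad|\nabla\theta(t,0)+e_2|\le h^\eta,\qquad\|\nabla\theta(t)\|_{L^\infty}-1\le1/\LL.$$
It is \emph{strictly} $h$-stratified if these three inequalities hold with their right-hand sides halved.
\end{defi}

Note that $U$ is not required to solve any equation.

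\begin{prop}\label{step}
Let $J\in\NN$, and let $h$ be small enough in terms of $J$ and $\beta$. Let $0\le\kappa\le h^3$ and let $U=(v,\theta)$ be $h$-stratified. There exist an odd $W\in C^1([-\LL^2,0];H^\infty)$ with divergence-free velocity, and numbers $t_\sharp,\sigma$ with $-t_\sharp\asymp1$ and $\sigma^2\asymp h^{\eta-1}$, such that:
\begin{enumerate}
\item $W=0$ for $t\le-\LL^2/2$, and $\|W\|_{L^\infty_tL^2}\le1$;
\item $\|\EE_\kappa(U+W)-\EE_\kappa(U)\|_{L^\infty_tL^2}\le h^J(1+\|v\|_{L^\infty_tL^\infty})$;
\item the rescaling of $U+W$ by $(t_\sharp,\sigma,h^{1+12\eta})$ is strictly $h^b$-stratified.
\end{enumerate}
The implicit constants depend only on $J$ and $\beta$.
\end{prop}

The new diffusivity is $O(h^{3+c_0})$, hence at most $(h^b)^3$, and the proposition can be iterated. This is where $\beta<\frac12$ is used.

The proof occupies the rest of this section and the next one. We fix $J$. Constants may depend on $J$, on $\beta$ and on the number of derivatives involved, but not on $h,\kappa,U$. We set
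$$E=(J+10)\LL,\qquad\mu=1-\frac\iota{2(J+10)},$$
so that
\begin{equation}\label{muE}
e^{-\mu E}\le h^{J+9},\qquad e^{(1-\mu)E}=h^{-\iota/2}.
\end{equation}
All the perturbations will vanish for $t\le-E$.

\subsection{Affine models}
A \emph{model} is a real analytic path $N:\,]-\infty,0]\to SL_2(\RR)$, independent of $h$, such that $N-I$ and $\dot N$ are $O(e^{\mu t})$. We put $M=(N^T)^{-1}$, so that $M\xi^\perp=(N\xi)^\perp$. One should think of the velocity $\dot MM^{-1}x$ and the temperature $-Ne_2\cdot x$.

For $\xi$ in the cone $\mathcal C=\{|\xi_1|>\mu|\xi|\}$, let $a_\xi$ be the solution of
\begin{equation}\label{kelvin}
\frac d{dt}\big(|N\xi|^2\dot a_\xi\big)=\xi_1(N\xi)_1\,a_\xi,\qquad a_\xi(t)\sim e^{t|\xi_1|/|\xi|}\quad(t\to-\infty).
\end{equation}
It is obtained by solving a Volterra equation from $-\infty$. It is even, smooth and homogeneous of degree $0$ in $\xi$, and depends continuously on the parameters of the model. The functions $a_\xi,\dot a_\xi,\ddot a_\xi$ and their $\xi$-derivatives are $O(e^{\mu t})$, locally uniformly in $\mathcal C$.

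Let $\eta/2\le\gamma\le\eta$. We say that an odd $U\in C^1([-E,0];H^\infty)$ \emph{follows $N$ to order $\gamma$} if
\begin{equation}\label{follow}
\begin{gathered}
\|\nabla v\|_{L^\infty}\lesssim h^\eta+e^{\mu t},\qquad\|\nabla\theta\|_{L^\infty}\le1+1/\LL+Ce^{\mu t},\\
|\nabla v(t,0)-\dot MM^{-1}|+|\nabla\theta(t,0)+Ne_2|\lesssim h^\gamma,\\
\|\nabla^iU\|_{L^\infty}\lesssim h^\gamma\quad\text{for each }i\ge2.
\end{gathered}
\end{equation}
This property is preserved by zooms with $\ell\le1$. By Bernstein's inequality, an $h$-stratified pair follows $N=I$ to order $\eta$.

Assume \eqref{follow}, and let $X$ be the flow of $v$ with $X(-E,y)=y$. Set
$$g=\nabla X^T\nabla X,\qquad\bar\omega=\omega\circ X,\qquad\bar\theta=\theta\circ X.$$
Gronwall's lemma gives $|\nabla X-I|\lesssim e^{\mu t}+Eh^\gamma$, and
\begin{equation}\label{flow}
|\nabla X(t,0)-M(t)|+\|\nabla^iX\|_{L^\infty}\lesssim Eh^\gamma\qquad(i\ge2).
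\end{equation}
Likewise, the coefficients $g,\dot g,\bar\omega,\nabla X_2,\nabla\bar\theta$ have all their $y$-derivatives of size $O(Eh^\gamma)$. At $y=0$ they differ by $O(Eh^\gamma)$ from their \emph{model values}, which are computed with $X=M(t)y$ and $\bar\theta=-y_2$.

We write a perturbation of $U$ as $W=(\nabla X\,u,\T)\circ X^{-1}$, with $\dv u=0$. After multiplication of the velocity equation by $\nabla X^T$, the equation $\EE_\kappa(U+W)=\EE_\kappa(U)$ becomes
\begin{equation}\label{lag}
\left\{\begin{array}{l}
\partial_t(gu)+\bar\omega u^\perp+u\cdot\nabla(gu)-\frac12\sum_{i,j}u_iu_j\nabla g_{ij}+\nabla p=\T\nabla X_2\\[2pt]
\partial_t\T+u\cdot\nabla\bar\theta+u\cdot\nabla\T+\kappa\mathcal K\T=0,
\end{array}\right.
\end{equation}
where $\mathcal K\T=\big(|\DD|^\beta(\T\circ X^{-1})\big)\circ X$.

\subsection{Anisotropic norms}
Given a unit vector $\nu$ and $1\le K\le1/h$, we set $Z=(K^{-1}\nu\cdot\nabla,\nu^\perp\cdot\nabla)$ and, for $s\in\NN$,
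$$\|f\|_s=K\sum_{|\alpha|\le s}\|Z^\alpha f\|_{H^{-1/2}}.$$
Clearly $\|cf\|_s\lesssim\|c\|_{C^{s+1}}\|f\|_s$. The point of the next lemma is that the transport term costs no power of $K$.

\begin{lemm}\label{norms}
If $\dv u=0$, then
\begin{gather}
\|f\|_{L^2}\lesssim K^{-1/2}\|f\|_1,\qquad\|f\|_{L^\infty}\lesssim\|f\|_2,\qquad\|u\cdot\nu\|_{L^\infty}\lesssim K^{-1}\sqrt\LL\,\|u\|_3,\label{n1}\\
\|ff'\|_s\lesssim\sqrt\LL\,\|f\|_{s+3}\|f'\|_{s+3},\qquad\|u\cdot\nabla f\|_s\lesssim\sqrt\LL\,\|u\|_{s+4}\|f\|_{s+4}.\label{n2}
\end{gather}
\end{lemm}

\begin{proof}
By rotation we take $\nu=e_1$. With $\tilde\xi=(\xi_1/K,\xi_2)$ we have $\langle\xi\rangle\le K\langle\tilde\xi\rangle$ and
$$\int\langle\xi\rangle\langle\tilde\xi\rangle^{-4}d\xi\lesssim K^2,\qquad\int\langle\xi\rangle^{-1}\langle\tilde\xi\rangle^{-4}d\xi\lesssim\LL.$$
Incompressibility gives $|\hat u_1|\le|\xi_2||\xi|^{-1}|\hat u|\lesssim\langle\tilde\xi\rangle\langle\xi\rangle^{-1}|\hat u|$. So \eqref{n1} follows from the Cauchy-Schwarz inequality.

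The second integral also gives $\|f\|_{H^{-1/2}}\lesssim\sqrt\LL\sum_{|\alpha|\le2}\|Z^\alpha f\|_{L^1}$. Together with Leibniz's rule and the $L^2$ bound in \eqref{n1}, this proves the estimate of $ff'$. Finally, $u\cdot\nabla f=\partial_1(u_1f)+\partial_2(u_2f)$. The second term has just been treated. For the first one,
$$\|\partial_1(u_1f)\|_s\lesssim K^{3/2}\sum_{|\alpha|\le s+1}\|Z^\alpha(u_1f)\|_{L^2}\lesssim K^{3/2}\,\frac{\sqrt\LL\,\|u\|_{s+4}}K\,\frac{\|f\|_{s+2}}{K^{1/2}}.\qedhere$$
\end{proof}

\subsection{Construction of a layer}
Let $\phi(y)=\varphi(K\nu\cdot y,\nu^\perp\cdot y)$, where $\varphi$ is real and odd, and stays in a bounded subset of a fixed finite-dimensional space of functions with $\hat\varphi\in C_c^\infty(\{\xi_1\ne0\})$. Assume that $\xi/|\xi|$ stays in a fixed compact subset of $\mathcal C$ on the spectrum of $\phi$. For an amplitude $\delta$, define $V^0=(u^0,\T^0)$ by
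\begin{equation}\label{V0}
\hat u^0=\delta\,\dot a_\xi(t)\frac{\xi^\perp}{\xi_1}\hat\phi,\qquad\hat\T^0=\delta\,a_\xi(t)\hat\phi.
\end{equation}

\begin{prop}\label{layer}
Let $U$ follow $N$ to order $\gamma$, let $\kappa\le h^2$ and $h^\eta\le\delta\le h^\gamma$. There is an odd $V=(u,\T)\in C^1([-E,0];H^\infty)$, with $\dv u=0$ and $V(-E)=V^0(-E)$, and there is a pressure $p$, such that for every $s$
\begin{equation}\label{Vest}
\|V-V^0\|_s\lesssim h^{\gamma-\iota}\delta e^{\mu t},\qquad\|V\|_s+\|\partial_tV\|_s+\|\nabla p\|_s\lesssim\delta e^{\mu t},
\end{equation}
and \eqref{lag} holds up to remainders which are $O(h^{J+5}e^{\mu t})$ in $\|\cdot\|_s$. Moreover $V$ depends polynomially on $\varphi$.

Let $\chi$ be a fixed smooth function of $t+E$, equal to $0$ near $t=-E$ and to $1$ for $t\ge-E+1$. Then the \emph{layer} $W=\chi\,(\nabla X\,u,\T)\circ X^{-1}$ satisfies
\begin{equation}\label{res}
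\|\EE_\kappa(U+W)-\EE_\kappa(U)\|_{L^2}\lesssim h^{J+5}.
\end{equation}
\end{prop}

\begin{proof}
$\bullet$ {\sl The operators.} For a vector field $f$, let $Qf$ be the divergence-free field such that $gQf-f$ is a gradient, namely
$$Qf=(\nabla X)^{-1}\Big(\PP\big[((\nabla X^T)^{-1}f)\circ X^{-1}\big]\Big)\circ X.$$
The map $X$ is bi-Lipschitz and preserves the measure. So $Q$ is bounded on $L^2$ and $H^1$, and by duality and interpolation on $H^{-1/2}$. We have
$$Qf=\PP f-\PP((g-I)Qf),\qquad\partial_jQf=Q\big(\partial_jf-(\partial_jg)Qf\big).$$
The second identity shows that $Q$ is bounded for each norm $\|\cdot\|_s$. Applying $Q$, we write \eqref{lag} as
$$\partial_tV=\mathcal AV+\mathcal N(V),\qquad\mathcal AV=\big(Q(\T\nabla X_2-\dot gu-\bar\omega u^\perp),\,-u\cdot\nabla\bar\theta\big),$$
where $\mathcal N$ gathers the quadratic terms and the diffusion. We have
$$\mathcal K\T(y)=\int c(t,y,z)\frac{\T(y)-\T(y+z)}{|z|^{2+\beta}}dz,\qquad c=\frac{c_\beta|z|^{2+\beta}}{|X(t,y+z)-X(t,y)|^{2+\beta}}.$$
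The function $c$ and its $y$-derivatives are bounded uniformly in $z$, and $\|\T-\T(\cdot+z)\|_s\lesssim\min(1,K|z|)\|\T\|_{s+1}$. Hence $\kappa\|\mathcal K\T\|_s\lesssim\kappa K^\beta\|\T\|_{s+1}\le h\|\T\|_{s+1}$. With \eqref{n2} we conclude that, if $\|V\|_{s+4}+\|V'\|_{s+4}\lesssim\delta$,
\begin{equation}\label{Nlip}
\|\mathcal N(V)-\mathcal N(V')\|_s\lesssim\sqrt\LL\,h^\gamma\|V-V'\|_{s+4}.
\end{equation}

$\bullet$ {\sl The linear estimate.} By interpolation between $L^2$ and $H^1$ and by duality, the map $u\mapsto u\cdot\nabla\bar\theta$ has norm at most $\|\nabla\bar\theta\|_{L^\infty}+C\|\nabla^2\bar\theta\|_{L^\infty}$ on $H^{-1/2}$. The first component of $\mathcal AV$ is $\PP(\T e_2)$, up to an operator of norm $O(e^{\mu t}+Eh^\gamma)$. Therefore $\mathcal A$ has norm at most $1+\e(t)$ on $H^{-1/2}$, where
\begin{equation}\label{eps}
\e(t)=1/\LL+C(e^{\mu t}+Eh^\gamma),\qquad\int_{-E}^0\e(t)dt\lesssim1.
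\end{equation}
Moreover $\|[Z^\alpha,\mathcal A]V\|_0\lesssim\|V\|_{|\alpha|-1}$. By induction on $s$, the solution of $\partial_tV=\mathcal AV+S$ with $V(-E)=0$ satisfies
$$\|V(t)\|_s\lesssim E^s\int_{-E}^te^{t-\tau}\|S(\tau)\|_sd\tau.$$
Put $[V]_s=\sup_te^{-\mu t}\|V(t)\|_s$. In view of \eqref{muE},
\begin{equation}\label{lin}
[V]_s\lesssim E^{s+1}h^{-\iota/2}[S]_s.
\end{equation}

$\bullet$ {\sl The iteration.} The pair $V^0$ solves the linear inviscid part of \eqref{lag} when the coefficients are replaced by their model values. Indeed, $\partial_t\T^0=u^0_2$, and the scalar product of the Fourier transform of the first equation with $\xi^\perp$ is \eqref{kelvin}.

The functions $V^0,\partial_tV^0$ are Schwartz functions of $(K\nu\cdot y,\nu^\perp\cdot y)$ of size $\delta e^{\mu t}$, with spectrum in $|\xi|\asymp K$. So they are $O(\delta)$ in $[\,\cdot\,]_s$, and so are their products with $\langle y\rangle^2$. The difference between a coefficient and its model value, divided by $\langle y\rangle^2$, is $O(Eh^\gamma)$ in $C^{s+1}$. Thus
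$$[\partial_tV^0-\mathcal AV^0]_s\lesssim Eh^\gamma\delta.$$
Define $V^{j+1}$ by $\partial_tV^{j+1}=\mathcal AV^{j+1}+\mathcal N(V^j)$ and $V^{j+1}(-E)=V^0(-E)$. By \eqref{Nlip}, \eqref{lin} and induction on $j$,
$$[V^{j+1}-V^j]_s\le C_{j,s}\,h^{(j+1)(\gamma-\iota)}\delta\qquad\text{for all }j,s.$$
We take $V=V^{j+1}$, with $j$ large and depending only on $J$ and $\eta$. The remainder is $\mathcal N(V^j)-\mathcal N(V^{j+1})$, which has the required size. The bounds on $\partial_tV$ and $\nabla p$ are read from the equations. Oddness is preserved at each step.

Finally, the cut-off produces an error supported in $t\le-E+1$, where $\|V\|_s\lesssim h^{J+9}$. This gives \eqref{res}.
\end{proof}

We fix once and for all a real function $\varphi_0$, odd in the first variable and even in the second, such that $\hat\varphi_0\in C_c^\infty(\{\xi_1\neq0\})$, $\widehat{\partial_1\varphi_0}\ge0$ and $\partial_1\varphi_0(0)=1$. In particular $|\partial_1\varphi_0|\le1$.

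Given a model $N$, a vector $\nu\in\mathcal C$ and $c\in\RR$, we define a new model by
\begin{equation}\label{kick}
N'\xi=N\xi-c\,a_\nu(t)\,(\nu^\perp\cdot\xi)\,N\nu.
\end{equation}
We say that $N'$ is obtained from $N$ by a \emph{kick}.

\begin{lemm}\label{lkick}
Let $U$ follow $N$ to order $\gamma\ge\eta/2+\iota$, and let $\kappa\le h^2$. There is a layer $W$ such that the zoom of $U+W$ by $h^{2\eta}$ follows $N'$ to order $\gamma-\iota$.
\end{lemm}

\begin{proof}
Changing $c$, we may assume $|\nu|=1$. Apply Proposition \ref{layer} with $\delta=1/K=h^\eta$ and $\varphi=c\nu_1\varphi_0$. By \eqref{n1}, $\|\nabla^iW\|_{L^\infty}\lesssim K^{i-1}e^{\mu t}$. This gives the first and third lines of \eqref{follow} after the zoom. On the spectrum of $\phi$ we have $\xi/|\xi|=\pm\nu+O(1/K)$. Hence, up to $O(h^{\gamma-\iota})$,
$$\nabla u(t,0)=c\,\dot a_\nu\,\nu^\perp\nu^T,\qquad\nabla\T(t,0)=c\nu_1a_\nu\,\nu.$$
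Up to the same error, the layer adds $c\dot a_\nu M\nu^\perp\nu^TM^{-1}$ to $\nabla v(t,0)$, and $c\nu_1a_\nu N\nu$ to $\nabla\theta(t,0)$. Since $M'=M(I+ca_\nu\nu^\perp\nu^T)$, these are exactly the increments of $\dot MM^{-1}$ and of $-Ne_2$.
\end{proof}

\section{Stopping a layer}\label{s6}

We prove Proposition \ref{step} by adding five layers. The first three are kicks, the fourth is a small correction, and the fifth creates the large gradient. The fifth layer is concentrated on a material line which is initially vertical. We shall arrange that, at some time, this line is horizontal at the origin and the fluid in the layer is at rest.

\subsection{Choice of the model}
For a model $N$ we write $k=Ne_1$. We denote by $a$ a positive multiple of $a_{e_1}$, and we set $r=|k|^2\dot a/a$. These functions satisfy
\begin{equation}\label{ric}
\frac d{dt}(|k|^2\dot a)=k_1a,\qquad\dot r=k_1-\frac{r^2}{|k|^2},\qquad r(-\infty)=1.
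\end{equation}

\begin{lemm}\label{model}
There are a model $N_2$, obtained from $I$ by two kicks, a time $t_*<0$ and an integer $j_0\ge1$ with the following properties. We have $a>0$ and $r\ge0$ on $]-\infty,0]$, and $r>0$ on $]-\infty,t_*[$. At $t_*$, the functions $r$ and $k_1$ vanish to the exact orders $2j_0$ and $2j_0-1$.
\end{lemm}

\begin{proof}
Take $\e_0>0$ such that $\nu=(1,\e_0)\in\mathcal C$. The kick in the direction $e_1$ with $c=1/\e_0$ gives a model with $N_1e_1=e_1$ and $N_1\nu=(1-e^t,\e_0)$. For this model, \eqref{kelvin} shows that $a_\nu>0$ on $]-\infty,0]$. A second kick, in the direction $\nu$ with $c=-\lambda/\e_0$, gives
$$k=e_1-\lambda a_\nu(t)\,(1-e^t,\e_0).$$
Let $w=|k|^2\dot a$, and let $S$ be the set of $\lambda\ge0$ such that $w>0$ on $]-\infty,0]$. It contains $0$. It is open in $[0,\infty[$, because $e^{-t}w$ has a positive limit at $-\infty$, locally uniformly in $\lambda$.

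Let $\lambda\in S$ be large. For $t\le t_\lambda=-\mu^{-1}\log\lambda$ we have $|k|\le C$, with $C$ independent of $\lambda$. Then $\dot r\le1-r^2/C^2$, and $r(t_\lambda)\le C$. Consequently
$$0<r(0)\le C+\int_{t_\lambda}^0k_1dt\le C+|t_\lambda|-\lambda\int_{-1}^0a_\nu(1-e^t)dt,$$
which shows that $S$ is bounded.

We choose the smallest $\lambda\ge0$ outside $S$. Then $w\ge0$, $a>0$, and $w$ has a first zero $t_*$. Since $\dot w(0)=a(0)>0$, we cannot have $w(0)=0$. So $t_*$ is an interior minimum of the analytic function $w$, hence a zero of even order. Finally $k_1=\dot w/a$.
\end{proof}

We normalize $a(t_*)=1$. A third kick, in the direction $e_1$, gives the model
\begin{equation}\label{N3}
N\xi=N_2\xi-c\,a(t)\,\xi_2\,k(t),
\end{equation}
where $c$ is to be chosen. It has the same $k$, $a$ and $r$ as $N_2$.

\subsection{A Burgers equation and its control}
Let $U$ follow $N$, and let $X$ be its flow. On the line $y=(0,z)$ we consider the functions
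$$m=|\partial_2X|^2,\qquad n=\partial_2X_2,\qquad G=-\partial_2\bar\theta.$$
They are even in $z$, and their model values are $|k|^2$, $k_1$ and $1$.

Fix an integer $d\ge1/\eta$. Let $\mathcal P$ be the space of odd polynomials in two variables $(z,\T)$ which have degree at most $d$ and are divisible by $\T$. We associate with $U$ the $\mathcal P$-valued solution of
\begin{equation}\label{burg}
\partial_tF+(\partial_z+G\partial_\T)\frac{F^2}{2m}=n\T,\qquad F(-E)=r(-E)\T.
\end{equation}
Here the equation is expanded at $(z,\T)=0$ and the terms of degree larger than $d$ are dropped, so that \eqref{burg} is an ordinary differential equation in $\mathcal P$. We shall see that $F$ gives the momentum of a particle of the last layer in terms of its position $z$ and its excess temperature $\T$.

For the model values, the solution is $F=r\T$. Let $\mathcal D=\partial_z+\partial_\T$. The linearized equation at this solution is $\partial_tf+\frac{\dot a}a\mathcal D(\T f)=S$. It is solved along characteristics:
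\begin{equation}\label{duh}
f(t,z,\T)=\int^t\varrho\,S\big(\tau,z-(1-\varrho)\T,\varrho\T\big)d\tau,\qquad\varrho=\frac{a(\tau)}{a(t)}\in\,]0,1].
\end{equation}
Since $S$ is divisible by $\T$ and $a\asymp e^t$, the integrand is $O(e^{2(\tau-t)}|S(\tau)|)$.

Replacing $k$ by $k+\kk(t,z)$ in $m=|k|^2$ and $n=k_1$ produces, to first order, the source
$$S=\kk_1\T+\mathcal D\big(r^2\T^2\,k\cdot\kk/|k|^4\big).$$
We denote by $f[\kk]$ the corresponding solution \eqref{duh}, integrated from $-\infty$. For a real odd $\phi$ with $\hat\phi\in C_c^\infty(\mathcal C)$ we set
$$\kk_\phi(t,z)=\frac1{(2\pi)^2}\int i\xi_2e^{i\xi_2z}\,a_\xi(t)\frac{N(t)\xi}{\xi_1}\hat\phi(\xi)d\xi.$$

\begin{lemm}\label{onto}
The constant $c$ in \eqref{N3} can be chosen so that the linear map $\phi\mapsto f[\kk_\phi](t_*)$ is onto $\mathcal P$.
\end{lemm}

\begin{proof}
The range is closed. So it contains the responses to the plane waves $\sin(\lambda\,\xi\cdot y)$ with $\xi=(1,\e)\in\mathcal C$, $\e>0$ and $\lambda>0$. For such a wave,
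$$\kk=\Phi'(z)\zeta_\e(t),\qquad\zeta_\e=a_\xi N\xi,\qquad\Phi(z)=\sin(\lambda\e z).$$
Taking linear combinations in $\lambda$, we see that the range contains $f[\Phi'\zeta_\e](t_*)$ for every odd polynomial $\Phi$ of degree at most $d$.

Fix $a_0\in\,]0,1[$, let $t_0<t_*$ be the time at which $a(t_0)=a_0$, and take $\e=1/(ca_0)$. Then $N\xi=(1-a/a_0)k+\e N_2e_2$. By Lemma \ref{flip} in the appendix, any sequence $c\to\infty$ has a subsequence along which $\e\zeta_\e$ converges boundedly on $]-\infty,t_*]$ to
$$\zeta=\psi\,k\,\mathbf 1_{t>t_0}.$$
Here $\psi\not\equiv0$ solves the first equation of \eqref{ric}, and $\psi(t_0)=0$. The Wronskian $\mathcal W=|k|^2(a\dot\psi-\dot a\psi)$ is then a nonzero constant. By \eqref{duh}, the responses converge to $f[\Phi'\zeta](t_*)$, which we now compute.

For $t>t_0$, the function $\tilde f=f[\Phi'\zeta]-r\psi\Phi'\T$ solves the linearized equation with the source
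$$\Big(k_1\psi-\frac d{dt}(r\psi)\Big)\Phi'\T=-\mathcal W\frac{\dot a}{a^2}\Phi'\T,$$
and it vanishes at $t_0$. Since $r(t_*)=0$, formula \eqref{duh} gives
$$f[\Phi'\zeta](t_*)=-\mathcal W\int_{a_0}^1\Phi'\big(z-(1-a)\T\big)\T\,da=-\mathcal W\big(\Phi(z)-\Phi(z-(1-a_0)\T)\big).$$
Let $\Phi=z^j$, with $j\le d$ odd, and let $a_0$ take $d$ distinct values. By Vandermonde's determinant, the resulting polynomials span $\mathcal P$. Spanning is an open condition, so a large $c$ in a common subsequence is suitable.
\end{proof}

The model $N$ is now fixed. We start from the pair $U$ of Proposition \ref{step} and apply Lemma \ref{lkick} three times. After a total zoom by $h^{6\eta}$, we obtain a pair $U_3$ which follows $N$ to order $\eta-3\iota$. The zooms of this section up to the last layer amount to $h^{9\eta}$, so the diffusivity stays below $h^2$.

\begin{prop}\label{tune}
There are a layer $W_4$ and a time $t_\sharp=t_*+o(1)$ such that $U_4=U_3+W_4$ follows $N$ to order $\eta/2$, and the functions associated with $U_4$ satisfy
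$$F=r\T+O(h^{\eta/2})\ \text{ on }[-E,0],\qquad F(t_\sharp)=0,\qquad n(t_\sharp,0)=0.$$
\end{prop}

\begin{proof}
Let $P\mapsto\phi_P$ be a linear right inverse of the map of Lemma \ref{onto}, and let the coefficients of $P$ range over $[-1,1]$. We apply Proposition \ref{layer} with $K=1$, $\nu=e_1$, $\gamma=\eta/2$, $\delta=h^{\eta/2}$ and $\phi=\phi_P$. Clearly $U_4$ follows $N$ to order $\eta/2$.

The flow of $U_4$ is $X\circ Y$, where $X$ is the flow of $U_3$ and $Y$ that of $\chi u$. By \eqref{Vest}, in every $C^s$ norm,
$$Y-y=\int_{-\infty}^tu^0d\tau+O(h^{\eta-\iota}),\qquad\chi\T=\T^0+O(h^{\eta-\iota}).$$
Recall that $u_2^0=\partial_t\T^0$ and $M\xi^\perp=(N\xi)^\perp$. Using \eqref{flow} for $U_3$, we find that the Taylor coefficients at $z=0$ satisfy
$$\partial_2(X\circ Y)(t,0,z)=(k+\delta\kk_\phi)^\perp+O(h^{3\eta/4}),\qquad G=1+O(h^{3\eta/4}).$$
By \eqref{duh} and a continuity argument, the solution of \eqref{burg} exists on $[-E,0]$ and $F-r\T=O(\delta)$. The terms neglected in the linearization are then $O(\delta^2)$, so that for $t$ near $t_*$
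$$F(t)=r(t)\T+\delta f[\kk_\phi](t)+O(h^{3\eta/4}).$$
Let $\tau_0=\delta^{1/(2j_0-1/2)}$. For $|t-t_*|\le\tau_0$ we have $r(t)=O(\tau_0^{2j_0})=o(\delta)$. Hence, uniformly in $P$,
$$F(t)=\delta\,(P+o(1)),\qquad n(t,0)=k_1(t)+O(\delta).$$
The numbers $k_1(t_*\pm\tau_0)$ have opposite signs and size $\tau_0^{2j_0-1}\gg\delta$. The Poincar\'e-Miranda theorem, applied to the continuous map $(t,P)\mapsto(n(t,0),F(t))$, concludes the proof.
\end{proof}

\subsection{The last layer}
We zoom $U_4$ by $\ell_0=h^{3\eta}$ and keep the same notations. Thus $F$ is replaced by $\ell_0^{-1}F(t,\ell_0z,\ell_0\T)$. In the region $|z|\le2h^{-\eta}$, $|\T|\le1$, the following facts hold.

(a) Equation \eqref{burg}, now without truncation, holds up to $O(h^{2\eta d}|\T|)=O(h^2|\T|)$.

(b) We have $G\asymp1$ and $|\partial_zF|+|\partial_\T F-r|\lesssim h^{\eta/2}$.

(c) We have $|F|\lesssim|\T|\,|t-t_\sharp|\,(|t-t_\sharp|+h^{4\eta})$.

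\noindent To see (c), note that before the zoom all the coefficients of $F$ are $O(|t-t_\sharp|)$. The coefficient of $\T$ is $O(|t-t_\sharp|^2)$, because $n(t_\sharp,0)=0$. The other monomials have degree at least $3$.

We now apply Proposition \ref{layer} with
$$\nu=e_1,\qquad K=1/h,\qquad\delta=h^\eta,\qquad\gamma=\eta/2,\qquad\varphi=\pm\varphi_0.$$
We take the sign of $\partial_2X_1(t_\sharp,0)$. This number is comparable to $\pm1$, since $\partial_2X_2(t_\sharp,0)=0$. By \eqref{V0}, \eqref{Vest} and \eqref{n1},
\begin{equation}\label{gradT}
\nabla\T=\pm\delta K\big(a_{e_1}(t)\,\partial_1\varphi_0(Ky_1,y_2)\,e_1+O(h^{\eta/3})\big).
\end{equation}
We can therefore define $\sigma>0$ by
$$\sigma^2=\partial_2X_1(t_\sharp,0)\,\partial_1\T(t_\sharp,0)\asymp\delta K=h^{\eta-1}.$$

\begin{prop}\label{rest}
For $|t-t_\sharp|\le4\LL^2/\sigma$ we have $\|u(t)\|_{L^\infty}\lesssim\LL^2h^{4\eta}\delta/\sigma$.
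\end{prop}

\begin{proof}
The third estimate of \eqref{n1}, applied to $u$ and to $(\nabla p)^\perp$, gives
$$|u_1|+|\partial_2p|\lesssim h\sqrt\LL\,\delta e^{\mu t}.$$
Also $|\kappa\mathcal K\T|\lesssim h\delta e^{\mu t}$. Let $y(t)$ be a trajectory of $u$, and set $z=y_2$, $\pi=(gu)_2$ and $\mathsf e=h^{1-2\eta}\delta e^{\mu t}$. Along this trajectory, \eqref{lag} gives
\begin{equation}\label{traj}
\begin{gathered}
\dot z=\frac\pi{g_{22}}+O(\mathsf e),\qquad\dot\T=-\partial_2\bar\theta\,\frac\pi{g_{22}}+O(\mathsf e),\\
\dot\pi=\frac{\partial_2g_{22}}{2g_{22}^2}\pi^2+\T\,\partial_2X_2+O(\mathsf e).
\end{gathered}
\end{equation}
We distinguish two cases, according to whether $y(-E)$ belongs to the box $\{|y_1|\le h^{1-\eta},\,|y_2|\le h^{-\eta}\}$.

If it does not, then $|\pi|+|\T|\lesssim h\delta e^{-\mu E}$ at time $-E$, by the decay of $V^0$. With $\e$ of the form \eqref{eps}, we have
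$$\frac d{dt}(|\pi|+|\T|)\le(1+\e(t))(|\pi|+|\T|)+C\mathsf e.$$
By \eqref{muE}, it follows that $|\pi|\lesssim h^{1-3\eta}\delta$ on $[-E,0]$.

If it does, the trajectory stays in the doubled box. We may then evaluate the coefficients of \eqref{traj} at $y_1=0$, at the cost of another $O(\mathsf e)$. By (a), the difference $\Delta=\pi-F(t,z,\T)$ satisfies
$$\dot\Delta=\Big(\frac{\partial_zm}{2m^2}(\pi+F)-\frac{\partial_zF+G\partial_\T F}m\Big)\Delta+O(\mathsf e).$$
By (b) and $r\ge0$, the factor in front of $\Delta$ is at most $Ch^{\eta/2}$. Since $|\Delta(-E)|\lesssim\delta e^{-\mu E}$, we get $|\Delta|\lesssim h^{1-2\eta}\delta$.

In both cases (c) gives $|\pi|\lesssim\delta(h^{1-3\eta}+\LL^2h^{4\eta}/\sigma)$ for $|t-t_\sharp|\le4\LL^2/\sigma$. The second term dominates. The trajectories fill the plane and $|u|\lesssim|\pi|+|u_1|$, so the proof is complete.
\end{proof}

\subsection{End of the proof of Proposition \ref{step}}
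We stay in the units of the last layer. Let $W'$ be the sum of the five layers. We set $W=\Pi W'$, where $\Pi$ is a smooth radial cut-off to the frequencies $|\xi|\le h^{-1-\eta}$, equal to the identity for $|\xi|\le\frac12h^{-1-\eta}$.

Let $\bar v$ be $1$ plus the supremum of the velocity of $U$ in the original units. By \eqref{Vest} and the chain rule, for all $s$,
$$\|W'\|_{H^s}\lesssim h^{-1-s},\qquad\|\partial_tW'\|_{H^s}\lesssim h^{-4-s}\,\bar v.$$
Therefore, for all $j$,
$$\|W-W'\|_{H^3}\lesssim h^j,\qquad\|\partial_t(W-W')\|_{L^2}\lesssim h^j\,\bar v.$$
Undoing a zoom decreases $L^2$ norms. So (1) follows from \eqref{Vest}, and (2) follows by adding the five estimates \eqref{res}.

To prove (3), we rescale by $(t_\sharp,\sigma,h^{1+3\eta})$. This corresponds to the length $h^{1+12\eta}$ in the original units. The spectrum then lies in $|\xi|\le h^{2\eta}\le h^{b\eta}$, and the new time interval corresponds to a part of $\{|t-t_\sharp|\le4\LL^2/\sigma\}$. Let $(\tilde v,\tilde\theta)=U+W$, before this last rescaling. The pair $U$ and the first four layers contribute $O(1)$ to its gradient.

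By Bernstein's inequality and Proposition \ref{rest},
$$\|\nabla\tilde v\|_{L^\infty}\lesssim1+h^{-1-\eta}\|u\|_{L^\infty}\lesssim\LL^2h^{3\eta}\sigma.$$
Next, $\partial_2\T=O(\delta)$, so that
$$\nabla\tilde\theta\circ X=\partial_1\T\,(\partial_2X_2,-\partial_2X_1)+O(1).$$
Since $\partial_2X_2(t_\sharp,0)=0$ and $|\partial_t\partial_1\T|\lesssim\delta K$, we obtain
$$\nabla\tilde\theta(t,0)=-\sigma^2\big(e_2+O(\LL^2/\sigma)\big).$$
Finally, $|\partial_2X|=|k(t)|+O(Eh^{\eta/2}\langle y\rangle)$ by \eqref{flow}. The function $\partial_1\varphi_0$ decays rapidly and $|\partial_1\varphi_0|\le\partial_1\varphi_0(0)$. Hence \eqref{gradT} gives
$$\|\nabla\tilde\theta\|_{L^\infty}\le\sigma^2\big(1+O(h^{\eta/3})\big).$$
As $b<2$, these three estimates prove (3) for small $h$.\qed

\section{Proof of Theorem \ref{th2}}\label{s7}

\subsection{The iteration}
Let $h_{j+1}=h_j^b$ and $\LL_j=\log(1/h_j)$. We construct smooth odd pairs $U_j$ on $]-\infty,t_j]$, and parameters $\sigma_j,\ell_j$, such that the rescaling of $U_j$ by $(t_j,\sigma_j,\ell_j)$ is $h_j$-stratified and $1/(\sigma_j\ell_j^\beta)\le h_j^3$.

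Let $J_0$ be large in terms of $\beta$, and then let $h_0$ be small. Let $J_j\to\infty$ be a nondecreasing sequence, growing so slowly that Proposition \ref{step} applies to each couple $(J_j,h_j)$ and gives $h_j^{-3/4}\le\sigma^2\le h_j^{-1}$. We start with $t_0=0$, $\sigma_0=h_0^{-3}$, $\ell_0=1$ and
$$U_0=\Big(0,\,-\chi_0(t)\,\sigma_0^2\,h_0^{-2\eta}\varphi_0(h_0^{2\eta}x_2,h_0^{3\eta}x_1)\Big),$$
where $\chi_0$ is smooth, $\chi_0=0$ for $t\le-2$ and $\chi_0=1$ for $t\ge-1$.

Given $U_j$, we apply Proposition \ref{step} to its rescaling, and we call $W_j$ the perturbation written in the original variables. We put
$$t_{j+1}=t_j+t_\sharp/\sigma_j,\qquad\sigma_{j+1}=\sigma\sigma_j,\qquad\ell_{j+1}=h_j^{1+12\eta}\ell_j.$$
The condition on the diffusivity propagates, as observed after Proposition \ref{step}.

The product of the $h_i^{-1}$, $i<j$, is at most $h_j^{-1/(b-1)}$. So there is $C_*$, depending only on $\beta$, such that $\lambda_j=h_j^{-C_*}$ bounds $\sigma_{j+1}$, $1/\ell_{j+1}$ and the $L^2$ norms of $U_j$ and $W_j$. Both $U_j$ and $W_j$ have spectrum in the ball $B_j$ of radius $h_{j+1}^\eta/\ell_{j+1}\le\lambda_j$, and
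$$\|\EE_1(U_j+W_j)-\EE_1(U_j)\|_{L^2}\le\lambda_j^Ch_j^{J_j},$$
with an absolute constant $C$.

We replace $W_j$ by the function $\widetilde W_j$ of Lemma \ref{time} in the appendix, which is smooth in time, and we set $U_{j+1}=U_j+\widetilde W_j$. This replacement changes the residual, and the quantities in the definition of a stratified pair, by at most $\lambda_j^Ch_j^{J_j}$. Since $J_0$ is large and Proposition \ref{step} gives a strictly stratified pair, the induction goes on.

\subsection{Regularity of the force}
Let $s_j=t_j-\LL_j^2/\sigma_j$. Each interval $[s_{j+1},t_{j+1}]$ lies in the interior of $[s_j,t_j]$, and these intervals shrink to a point $T$. Since $\widetilde W_j=0$ for $t\le s_j$, there is a smooth pair $U=(v,\theta)$ on $]-\infty,T[$ such that $U=U_j$ for $t\le s_j$. It solves \eqref{B} with
$$(f_v,f_\theta)=\EE_1(U_0)+\sum_jR_j,\qquad R_j=\EE_1(U_{j+1})-\EE_1(U_j).$$

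Fix $s\in\NN$. By Lemma \ref{time} and induction on $j$, we have $\|\partial_t^iU_j\|_{L^2}\le\lambda_j\Lambda_j^i$ for $i\le s$, with $\Lambda_j=C_s^{j+1}\lambda_j^4$. For large $j$ this rate is at most $\lambda_j^5$. Consequently, on $]-\infty,T]$,
$$\|R_j\|_{L^2}\le\lambda_j^Ch_j^{J_j},\qquad\|\partial_t^iR_j\|_{L^2}\le C_i\lambda_j^{C(i+1)}\quad(i\in\NN),$$
and $R_j$ has spectrum in $|\xi|\le2\lambda_j$. We interpolate in time and use $J_j\to\infty$. This shows that, for all $i$ and $s$, $\|\partial_t^iR_j\|_{H^s}=O(1/\lambda_j)$.

The force therefore belongs to $C^\infty(]-\infty,T];H^\infty)$, and it vanishes for $t\le-2$. We extend it smoothly beyond $T$, with compact support in time, and we shall take $t=-3$ as the origin of time.

\subsection{Blow-up}
By construction,
$$\tfrac12\sigma_j^2\le\|\nabla\theta(s_j)\|_{L^\infty}\le2\sigma_j^2,$$
which proves the first assertion. The maximum principle for $\nabla\theta$ gives
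$$\|\nabla\theta(s_{j+1})\|_{L^\infty}\le\big(\|\nabla\theta(s_j)\|_{L^\infty}+C\big)\exp\int_{s_j}^{s_{j+1}}\|\nabla v\|_{L^\infty}dt.$$
Since $\sigma_{j+1}^2\ge h_j^{-3/4}\sigma_j^2$, the integral is at least $\LL_j/2$ for large $j$. On $[s_j,s_{j+1}]$ the spectrum of $v$ lies in $B_j$, and $v$ is bounded in $L^2$ by the energy estimate. Thus $\|\nabla v\|_{L^\infty}\lesssim1+\LL_j\|\omega\|_{L^\infty}$ on this interval. It follows that
$$\int_{s_j}^{s_{j+1}}\|\omega\|_{L^\infty}dt\ge c>0$$
for all large $j$. Summing over $j$ ends the proof.\qed

\appendix
\section{Two lemmas on differential equations}

We use the notations of the proof of Lemma \ref{onto}, and we put $B=1-a/a_0$ and $\rho=Bk+\e N_2e_2$. The function $\alpha=a_{(1,\e)}$ solves
\begin{equation}\label{aw}
\dot\alpha=w/|\rho|^2,\qquad\dot w=\rho_1\alpha,
\end{equation}
and $\zeta_\e=\alpha\rho$.

\begin{lemm}\label{flip}
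The functions $\e\zeta_\e$ are uniformly bounded on $]-\infty,t_*]$. Every sequence $\e\to0$ has a subsequence along which they converge pointwise to $\psi k\mathbf 1_{t>t_0}$, where $\frac d{dt}(|k|^2\dot\psi)=k_1\psi$, $\psi(t_0)=0$ and $\psi\not\equiv0$.
\end{lemm}

\begin{proof}
For $\e=0$ and $t\neq t_0$, substitute $\alpha=\psi/B$. Then $w=|k|^2(B\dot\psi-\dot B\psi)$, and \eqref{aw} is equivalent to $\frac d{dt}(|k|^2\dot\psi)=k_1\psi$. Hence, on $]-\infty,t_1]$ with any $t_1<t_0$, the pair $(\alpha,w)$ converges uniformly to a positive multiple of $(a/B,|k|^2\dot a)$.

The zero of $B$ at $t_0$ is simple, and $k$ and $N_2e_2$ are linearly independent. So on $[t_0-1,t_*]$
$$|\rho|\asymp|t-t_0|+\e.$$
For $t_0-1\le t\le t_0$ this gives $|\rho||\alpha|\lesssim1+\sup_{[t_0-1,t]}|w|$. By Gronwall's lemma, $\rho\alpha$ is bounded and $w$ is Lipschitz on $[t_0-1,t_0]$, uniformly in $\e$. Thus $\e\zeta_\e\to0$ uniformly for $t\le t_0$. Moreover $w\asymp1$ on $[t_0-1,t_0]$, because $\dot a>0$ there. Therefore $0\le\e\alpha(t_0)\lesssim1$.

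For $t\ge t_0$, let $I(\tau,t)=\int_\tau^t|\rho|^{-2}$. Then
$$\e\alpha(t)=\e\alpha(t_0)+w(t_0)\,\e I(t_0,t)+\int_{t_0}^tI(\tau,t)\rho_1(\tau)\,\e\alpha(\tau)d\tau.$$
The kernel $I(\tau,t)\rho_1(\tau)$ is bounded. The quantity $\e I(t_0,t)$ is bounded, and it is bounded below when $t\ge t_0+\e$. So $\e\alpha$ is bounded, and $\e\alpha(t)\ge c-C(t-t_0)$ for $t\ge t_0+\e$. By \eqref{aw} and Ascoli's theorem, a subsequence of $\e\alpha$ converges on $]t_0,t_*]$ to a bounded nonzero solution $\alpha_\infty$ of the equation with $\e=0$. We take $\psi=B\alpha_\infty$.
\end{proof}

\begin{lemm}\label{time}
Let $\lambda$ be large, and let $\mathsf B$ be a ball centered at $0$ of radius at most $\lambda$. On a time interval $]-\infty,t_1]$, let $U$ be smooth and $W$ of class $C^1$. Assume that both are odd, have divergence-free velocity, have spectrum in $\mathsf B$, and are bounded by $\lambda$ in $L^2$. Assume also that $W=0$ for $t\le t'$, and that
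$$\|\EE_1(U+W)-\EE_1(U)\|_{L^2}\le\e\le1.$$
Then there is a smooth odd $\widetilde W$, with divergence-free velocity and spectrum in $\mathsf B$, which vanishes for $t\le t'$ and satisfies
$$\|\widetilde W-W\|_{L^2}+\|\partial_t(\widetilde W-W)\|_{L^2}\lesssim\e.$$
Moreover, if $\Lambda\ge\lambda^4$ and $\|\partial_t^iU\|_{L^2}\le\lambda\Lambda^i$ for $i\le s$, then $\|\partial_t^i\widetilde W\|_{L^2}\le C_s\lambda\Lambda^i$ for $i\le s$.
\end{lemm}

\begin{proof}
Projecting the residual on the frequencies in $\mathsf B$, we get
$$\|\partial_tW-\mathcal G(U,W)\|_{L^2}\le\e.$$
Here $\mathcal G(U,0)=0$, and $\mathcal G$ is the sum of a linear map of norm $O(\lambda)$ and of bilinear maps of norm $O(\lambda^2)$. On the ball of radius $2\lambda$ of $L^2$, its Lipschitz constant is $O(\lambda^3)$.

Cover $]-\infty,t_1]$ by intervals $I$ of length $\lambda^{-4}$ with bounded overlap. Take a subordinate partition of unity with $|\partial_t^i\chi_I|\le C_i\lambda^{4i}$. On $I$, let $W_I$ be the solution of $\partial_tW_I=\mathcal G(U,W_I)$ which equals $W$ at the left endpoint. Gronwall's lemma gives
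$$\|W_I-W\|_{L^2}\lesssim\lambda^{-4}\e,\qquad\|\partial_t(W_I-W)\|_{L^2}\lesssim\e.$$
Differentiating the equation, we obtain $\|\partial_t^iW_I\|_{L^2}\le C_s\lambda\Lambda^i$ for $i\le s$. If $I$ meets $]-\infty,t']$, then $W_I=0$. The function $\widetilde W=\sum_I\chi_IW_I$ has all the required properties.
\end{proof}

\end{document}
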